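\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\rr}{\mathbf r}
\newcommand{\eps}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Attractors in non-analytic domains]{Internal waves in non-analytic 2D domains: attractors in every frequency band}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
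We study linear internal waves in a smooth convex two-dimensional aquarium. In an ellipse there are no wave attractors and the Poincar\'e operator has pure point spectrum. We prove that if attractors are absent from even one interval of frequencies, however short, then the boundary is real analytic. Hence every non-analytic aquarium, for instance one with a flat piece of wall, has attractors for an open dense set of frequencies, and its absolutely continuous spectrum is all of $[0,1]$. The analytic domains that escape this conclusion lie in a countable union of finite-dimensional families. No genericity, symmetry or closeness to an ellipse is assumed, and convexity can be replaced by $\lambda$-simplicity.
\end{abstract}

\maketitle

\section{Introduction}

Small disturbances of a stably stratified fluid travel along rays whose slope is fixed by their frequency. In a closed container the rays may converge to a closed polygon, called a wave attractor, on which the motion concentrates \cite{ML}. Whether this happens depends on the frequency and on the shape of the container.

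Let $\Omega\subset\R^2$ be a bounded, simply connected open set with $C^\infty$ boundary. The stream function of a fluid forced at frequency $\lambda\in(0,1)$ solves
\begin{equation}\label{eq:wave}
(\partial_t^2\Delta+\partial_{x_2}^2)u=f(x)\cos\lambda t,\qquad u|_{t=0}=\partial_tu|_{t=0}=0,\qquad u|_{\partial\Omega}=0 .
\end{equation}
Its long-time behavior is governed by the spectrum near $\lambda^2$ of the Poincar\'e operator
\[
P=\partial_{x_2}^2\Delta_\Omega^{-1},
\]
which is bounded and self-adjoint on $H^{-1}(\Omega)$. When $\Omega$ is $\lambda$-simple, the rays define a diffeomorphism $b(\bullet,\lambda)$ of $\partial\Omega$, the chess billiard map, with rotation number $\rr(\lambda)$. The definitions are recalled in \S\ref{sec:geom}.

Two regimes are understood. At Morse--Smale frequencies there is an attractor, $\rr$ is locally constant, and the spectrum is absolutely continuous \cite{DWZ}. When $\rr(\lambda)$ is Diophantine, the energy of $u$ stays bounded \cite{Li,CL}. Colin de Verdi\`ere and Li \cite{CL} also showed that in an ellipse the first regime is absent and $P$ has pure point spectrum. We ask which other containers can avoid attractors, even in a short range of frequencies.

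Call an open interval of frequencies a \emph{band} if $\Omega$ is $\lambda$-simple for every $\lambda$ in it. A band is \emph{unlocked} if $\rr$ is strictly increasing on it. For \eqref{eq:wave} this is equivalent to the absence of Morse--Smale frequencies in the band. It holds in particular when the corresponding part of the spectrum is pure point.

\begin{theorem}\label{thm:main}
If $\Omega$ has an unlocked band, then $\partial\Omega$ is real analytic. The same is true for the curved rays of a fluid with any real-analytic buoyancy frequency, as defined in \eqref{eq:ell}.
\end{theorem}

The conclusion concerns the whole boundary, although the hypothesis involves ray directions in an arbitrarily small range. Read in the other direction, the theorem produces attractors.

\begin{theorem}\label{thm:dense}
Suppose that $\partial\Omega$ is not real analytic, and let $\Lambda\subset(0,1)$ be the open set of $\lambda$ for which $\Omega$ is $\lambda$-simple.
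\begin{enumerate}
\item[(a)] The Morse--Smale frequencies are open and dense in $\Lambda$. In particular, the frequencies with irrational rotation number are nowhere dense.
\item[(b)] $\Spec_{\rm ac}(P)$ contains $\lambda^2$ for every $\lambda\in\Lambda$.
\item[(c)] If $\Omega$ is convex, then the Morse--Smale frequencies are dense in $(0,1)$ and $\Spec_{\rm ac}(P)=[0,1]$.
\end{enumerate}
\end{theorem}

Even among analytic domains, very few can have an unlocked band.

\begin{theorem}\label{thm:finite}
The set of domains for which \eqref{eq:wave} has an unlocked band is a countable union of Lipschitz images of bounded subsets of finite-dimensional Euclidean spaces. Here domains are compared by the Hausdorff distance between their boundaries.
\end{theorem}

We expect that this set consists of ellipses only, but we do not prove it. Theorems \ref{thm:main} and \ref{thm:finite} reduce that question to finite-dimensional families of analytic curves. Theorem \ref{thm:dense} does not exclude singular spectrum.

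The proof works near one Diophantine frequency. In an unlocked band, all rays close up at every rational rotation number. We linearize these conditions at a Fourier truncation of the boundary and recover each high Fourier coefficient of the remainder by summing over resonances. The sum can be inverted because every reflection shears phase space in the same direction. The main obstacle is that the linearized equations have poles at the four points where rays are tangent to the wall. We avoid the poles in two ways: by a cutoff on the real axis, and by moving into the complex domain. The first improves smoothness to a decay of Fourier coefficients faster than $e^{-B\log^2n}$ for every $B$. The second improves this to exponential decay.

\subsection{Related works}
The map $b$ was introduced by John \cite{John}, and the spectral theory of $P$ goes back to Aleksandrjan \cite{Al} and Ralston \cite{Ra}. Plateaus of $\rr$ were computed in particular basins by Maas--Lam \cite{ML} and by Manders--Duistermaat--Maas \cite{MDM}. The analysis of waves near attractors is due to Colin de Verdi\`ere--Saint-Raymond \cite{CS} and, in domains with boundary, to Dyatlov--Wang--Zworski \cite{DWZ}. J\'ez\'equel--Wang \cite{JW} treat small viscosity. In these three papers the Morse--Smale condition is a hypothesis. Ellipsoids are studied in \cite{CV}, and general families of circle maps without plateaus in \cite{Pa}.

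Genin--Khesin--Tabachnikov \cite{GKT} conjectured that an oval is an ellipse if its chess billiard is conjugate to a rotation for \emph{all} pairs of directions. The centrally symmetric case is proved in \cite{Ta}. That hypothesis supplies a continuum of pairs of directions with the same period, and the argument uses period two. In our problem gravity is fixed and each rotation number occurs at a single frequency. No bounded set of periods can suffice, see \S\ref{sec:ex}.

The closest earlier result concerns ordinary billiards. The first part of OpenAI's work on the near-boundary Birkhoff conjecture \cite{OAI} shows that a collar of caustics forces an analytic boundary. We share with it the plan of treating closing conditions as equations for high Fourier modes on complex strips. There the orbits are grazing and the linearized system is close to the identity. Here the band is arbitrary, and the linearized system is overdetermined and singular. Resonant Fourier coefficients were used as obstructions to periodicity by Ram\'irez-Ros \cite{RR} and Avila--De Simoi--Kaloshin \cite{ADK}. Huang--Kaloshin \cite{HK} proved an infinitesimal analogue of Theorem \ref{thm:finite} for ordinary billiards. Theorem \ref{thm:main} is also reminiscent of the relation between gap lengths and analyticity for Hill's operator \cite{Tr}.

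\section{Preliminaries}

\subsection{Geometric assumptions}\label{sec:geom}
Place the origin in $\Omega$. The rays are the level curves of
\begin{equation}\label{eq:ell}
\ell^\pm(x,\lambda)=x_2\pm\int_0^{x_1}\sqrt{\mathcal N(\tau)^2/\lambda^2-1}\;d\tau .
\end{equation}
For \eqref{eq:wave} the buoyancy frequency is $\mathcal N\equiv1$, and $\ell^\pm$ are positive multiples of the linear functions used in \cite{DWZ,CL}. In Theorem \ref{thm:main} we allow any real-analytic $\mathcal N$ with $\mathcal N(x_1)>\lambda$ on $\overline\Omega$. This corresponds to replacing $\partial_{x_2}^2$ by $\mathcal N(x_1)^2\partial_{x_2}^2$.

The domain is \emph{$\lambda$-simple} if each $\ell^\pm|_{\partial\Omega}$ has exactly two critical points, both nondegenerate. Then there are smooth orientation reversing involutions $\gamma^\pm$ of $\partial\Omega$ with $\ell^\pm\circ\gamma^\pm=\ell^\pm$. The chess billiard map is $b=\gamma^+\circ\gamma^-$, and its rotation number is $\rr(\lambda)\in(0,1)$. The frequency is \emph{Morse--Smale} if $b$ has periodic points and all of them are hyperbolic.

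\begin{proposition}[{\cite[\S2.2 and Theorem 2]{DWZ}, \cite{Ra}}]\label{prop:known}
On a band, $\pm\partial_\lambda\gamma^\pm>0$ in a positively oriented parametrization, and $\rr$ is continuous and nondecreasing. For $\mathcal N\equiv1$ the following also hold.
\begin{enumerate}
\item[(a)] The set of Morse--Smale frequencies is open, and $\rr$ is locally constant and rational on it. If $\rr$ is constant on an interval, almost every point of that interval is Morse--Smale.
\item[(b)] $\Spec(P)=[0,1]$, and the spectrum is purely absolutely continuous on the set of squares of Morse--Smale frequencies.
\end{enumerate}
\end{proposition}

The first sentence is proved in \cite{DWZ} for $\mathcal N\equiv1$. The proof uses only that, along a level curve of $\ell^\pm$, the function $\partial_\lambda\ell^\pm$ has positive derivative with respect to $\ell^\mp$. This holds for \eqref{eq:ell} in general.

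\subsection{One-dimensional dynamics}\label{sec:dyn}
Let $\T=\R/2\pi\Z$. From now on we assume that $\Omega$ has an unlocked band.

\begin{lemma}\label{lem:close}
If $\rr(\lambda)=j/m$ at a point $\lambda$ of the band, then the corresponding lift $F$ of $b$ satisfies $F^m=\id+2\pi j$.
\end{lemma}

\begin{proof}
At larger frequencies the rotation number exceeds $j/m$, so $F^m>\id+2\pi j$ everywhere. At smaller frequencies the inequality is reversed. Pass to the limit from both sides.
\end{proof}

Choose $\lambda_0$ in the band with $\rr(\lambda_0)$ Diophantine, and put $\alpha_0=\frac\pi2\rr(\lambda_0)$. Then $|\sin2n\alpha_0|$ is bounded below by a fixed negative power of $|n|$. By the theorem of Herman and Yoccoz \cite{He,Yo}, there is a smooth positively oriented parameter $p\in\T$ on $\partial\Omega$ in which $b(\bullet,\lambda_0)$ is a rotation. As observed in \cite[\S3.2]{CL}, the derivative of $\gamma^\pm$ is invariant under this rotation, so it equals $-1$. After shifting $p$ we have $\gamma^\pm(p,\lambda_0)=\pm2\alpha_0-p$.

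We describe the boundary by the pair
\[
Y=(Y_+,Y_-),\qquad Y_\pm(p)=\ell^\pm(x(p),\lambda_0).
\]
The function $Y_\pm$ is even about $\pm\alpha_0$. Its derivative has simple zeros on $\pm\alpha_0+\pi\Z$ and no others. These are four distinct points of $\T$. To prove Theorem \ref{thm:main} it suffices to show that the Fourier coefficients $\hat Y(n)$ decay exponentially.

Write $\ell(\bullet,\lambda_0+s)=\Phi_s\circ\ell(\bullet,\lambda_0)$, where $\ell=(\ell^+,\ell^-)$. The map $\Phi_s$ is analytic in all variables and $\Phi_0=\id$. The involutions at parameter $s$ are those that preserve the two components of $\Phi_s(Y)$. When $\mathcal N\equiv1$ we may rescale $\ell^\pm$ and reparametrize $s$ so that
\begin{equation}\label{eq:Phi}
\Phi_s(y_+,y_-)=(y_++sy_-,\;y_-+sy_+),
\end{equation}
whatever $\lambda_0$ is.

For a parameter $\alpha$ near $\alpha_0$, the reflections about $\pm\alpha$ generate the maps
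\[
g_l(\theta)=2l\alpha+(-1)^l\theta,\qquad l\in\Z .
\]
They satisfy $g_{\pm1}\circ g_l=g_{\pm1-l}$ and $g_l\circ g_{\pm1}=g_{l\pm(-1)^l}$. We write $g_l^0$ when $\alpha=\alpha_0$.

\subsection{Analytic approximants}\label{sec:approx}
Let $S_\eta=\{p\in\mathbb C/2\pi\Z:|\Im p|\le\eta\}$. Let $\|f\|_{k,\eta}$ be the $C^k$ norm on $S_\eta$, where $f$ is required to be holomorphic if $\eta>0$. We put $\|f\|_k=\|f\|_{k,0}$ and $\jb n=1+|n|$, and $\Pi_N$ denotes Fourier truncation to $|n|\le N$. Thus
\begin{equation}\label{eq:fourier}
|\hat f(n)|\le C\jb n^{-k}e^{-\eta|n|}\|f\|_{k,\eta},\qquad \|f\|_{k,\eta}\le\sum_n\jb n^ke^{\eta|n|}|\hat f(n)| .
\end{equation}

\begin{definition}
An \emph{$(A,D)$-approximant of width $\sigma\ge0$} is a smooth pair $X=(X_+,X_-)$, real on $\T$, such that $X_\pm$ is even about $\pm\alpha_0$ and $\|X\|_{A,\sigma}\le D$. We associate to it
\[
Z=Y-X,\qquad \eps=\|Z\|_4,\qquad h=Z_+X_-'-Z_-X_+' .
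\]
\end{definition}

The function $h$ measures the normal displacement between the two curves.

\smallskip
\noindent\textbf{Convention on constants.} In each statement of \S\ref{sec:approx} and \S\ref{sec:res}, all exponents are chosen first. Then $A$ is taken large enough, and $D$ is arbitrary. The statement holds when $\sigma$ and $\eps$ are small enough and $n$ is large enough. These thresholds and the constants $C,c$ may depend on $Y$, the exponents, $A$ and $D$, but never on $X$, $\sigma$ or $n$. By interpolation, $X^{(j)}(p)$ is then as close as we wish to $Y^{(j)}(\Re p)$ on $S_\sigma$, for $j\le A-2$. This lets us take some constants, denoted $C_Y$ and $c_Y$, to depend on $Y$ alone.
\smallskip

We use three elementary facts, all uniform for $0\le\eta\le\sigma$.
\begin{itemize}
\item The quotient $X_\pm'(p)/\sin(p\mp\alpha_0)$ is bounded away from zero on $S_\sigma$. So a function vanishing on $\pm\alpha_0+\pi\Z$ can be divided by $X'_\pm$ with the loss of one derivative and no loss of width.
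\item By \eqref{eq:fourier}, dividing the $n$-th Fourier coefficient by $\sin2n\alpha_0$ costs a fixed number of derivatives and no width.
\item If $\phi$ is holomorphic, real on $\R$, and $|\phi'|\le1+\kappa$, then $|\Im\phi(p)|\le(1+\kappa)|\Im p|$. So composition with such a map costs only the fraction $O(\kappa)$ of the width.
\end{itemize}

\begin{lemma}\label{lem:T}
There are an integer $\nu$, depending only on $\alpha_0$, and a linear operator $T$, depending on $X$, such that $Z=Th$ and, for each fixed $k$,
\[
\|Tf\|_{k,\eta}\le C\|f\|_{k+\nu,\eta},\qquad0\le\eta\le\sigma .
\]
\end{lemma}

\begin{proof}
On $\pm\alpha_0+\pi\Z$ we have $Z_\pm=\pm h/X_\mp'$. Let $Z^0_\pm$ be the combination of $1$ and $\cos(p\mp\alpha_0)$ that takes these two values. Then
\[
q=\frac{h-(Z^0_+X_-'-Z^0_-X_+')}{X_+'X_-'}
\]
has no poles. It equals $\zeta^+-\zeta^-$, where $\zeta^\pm=(Z_\pm-Z^0_\pm)/X'_\pm$ is odd about $\pm\alpha_0$. Oddness means $\hat\zeta^\pm(-n)=-e^{\pm2in\alpha_0}\hat\zeta^\pm(n)$. So $\hat\zeta^\pm(0)=0$, and for $n\ne0$ the numbers $\hat q(\pm n)$ determine $\hat\zeta^\pm(n)$ through a system with determinant of modulus $2|\sin2n\alpha_0|$. Finally $Z_\pm=Z^0_\pm+X'_\pm\zeta^\pm$. The same formulas make sense for any $f$ in place of $h$, and they define $T$.
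\end{proof}

Next we make both involutions of $X$ into reflections, to high order in the frequency.

\begin{lemma}\label{lem:nf}
Fix $R$ and $k$. There are real coefficients with $|s_j|+\|\phi_j\|_{k,\sigma}\le C$, $s_1\ge c_Y$ and $\|\phi_1\|_{1,\sigma}\le C_Y$ for which the following holds. Put
\[
s(\alpha)=\sum_{j=1}^Rs_j(\alpha-\alpha_0)^j,\qquad \phi_\alpha=\id+\sum_{j=1}^R\phi_j(\alpha-\alpha_0)^j,\qquad y=(y^+,y^-)=\Phi_{s(\alpha)}(X)\circ\phi_\alpha,
\]
and let $\tilde y^\pm=\frac12(y^\pm+y^\pm\circ g_{\pm1})$. For real $\alpha$ with $|\alpha-\alpha_0|\le\delta$ and $\delta$ small,
\begin{equation}\label{eq:nf}
\|y-\tilde y\|_{k,(1-C\delta)\sigma}\le C\delta^{R+1}.
\end{equation}
Moreover, the maps $\Gamma_l=\phi_\alpha\circ g_l\circ\phi_\alpha^{-1}$ satisfy, on $\T$,
\begin{equation}\label{eq:twist}
w_l:=\partial_\alpha\Gamma_l|_{\alpha=\alpha_0}=2l+\phi_1\circ g^0_l-(-1)^l\phi_1,\qquad \sgn(l)\,w_l\ge c_Y|l| .
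\end{equation}
\end{lemma}

\begin{proof}
Let $\dot\Phi=\partial_s\Phi_s|_{s=0}$ and
\[
\tau_\pm=\mp\frac{\dot\Phi^\pm(X)-\dot\Phi^\pm(X)\circ g^0_{\pm1}}{X'_\pm}.
\]
For $X=Y$ this is $\pm\partial_s\gamma^\pm$ at $s=0$. Hence $\tau_\pm\ge c_Y$ on $\T$ by Proposition \ref{prop:known}.

Expand $y^\pm(\pm\alpha+\theta)-y^\pm(\pm\alpha-\theta)$ in powers of $\alpha-\alpha_0$. Each coefficient is odd in $\theta$, so it can be divided by $X'_\pm(\pm\alpha_0+\theta)$. The $j$-th coefficient vanishes exactly when
\[
\phi_j+\phi_j\circ g^0_{\pm1}\mp s_j\tau_\pm=F_j^\pm .
\]
Here $F_j^\pm$ is even about $\pm\alpha_0$ and is determined by the earlier coefficients, and $F_1^\pm=\mp2$. The means of the two equations determine $\hat\phi_j(0)$ and $s_j$. In particular $s_1=4/(\hat\tau_+(0)+\hat\tau_-(0))$. For $n>0$ their $n$-th Fourier coefficients determine $\hat\phi_j(\pm n)$, again with determinant of modulus $2|\sin2n\alpha_0|$. The equations for $-n$ follow by evenness. Each step costs a bounded number of derivatives and no width, and Taylor's formula gives \eqref{eq:nf}.

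The equations for $j=1$ give $w_{\pm1-l}=\pm s_1\tau_\pm\circ g^0_l-w_l$. Since $w_0=0$, induction on $|l|$ proves \eqref{eq:twist}.
\end{proof}

\section{The resonance conditions}\label{sec:res}

For a pair $V=(V_+,V_-)$, thought of as a variation of $X$, define the following functions of $(\alpha,\theta)$:
\begin{gather*}
z=(z^+,z^-)=\big(D\Phi_{s(\alpha)}(X)V\big)\circ\phi_\alpha,\qquad \xi^\pm=\frac{z^\pm}{\partial_\theta\tilde y^\pm},\\
E^\pm=\tfrac12(\xi^\pm+\xi^\pm\circ g_{\pm1})=\frac{z^\pm-z^\pm\circ g_{\pm1}}{2\,\partial_\theta\tilde y^\pm},\qquad E=E^+-E^- .
\end{gather*}
The function $\xi^\pm$ has simple poles at $\theta\in\pm\alpha+\pi\Z$. The function $E^\pm$ has none, and its $C^k$ norm in $(\alpha,\theta)$ is at most $C\|V\|_{k+1}$. We write $\hat E(\alpha,m)$ for Fourier coefficients in $\theta$. Since $E^\pm$ is even about $\pm\alpha$,
\begin{equation}\label{eq:even}
\hat E(\alpha,-m)=e^{2im\alpha}\hat E(\alpha,m)\qquad\text{for }\alpha\in\tfrac\pi{2m}\Z .
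\end{equation}

\subsection{Linearization of the closing condition}

\begin{lemma}\label{lem:lin}
Let $B\ge1$ and $R\ge10(B+10)$. Suppose that
\[
n^{-1}\le\delta\le n^{-1/10},\quad \eps\le n^{-B-10},\quad n/2\le m\le2n,\quad \alpha\in\tfrac\pi{2m}\Z,\quad|\alpha-\alpha_0|\le\delta .
\]
Then for $V=Z$ we have
\[
\hat E(\alpha,m)=e_{m,\alpha}+\mathcal L_{m,\alpha}Z+O(n^3\eps^2).
\]
Here $|e_{m,\alpha}|\le Ce^{-(1-C\delta)\sigma m}$, and $\mathcal L_{m,\alpha}$ is a linear functional with
\[
|\mathcal L_{m,\alpha}V|\le n^{-B}e^{-(1-C\delta)\eta m}\|V\|_{4,\eta},\qquad0\le\eta\le\sigma .
\]
If the rotation number of $X$ is also strictly increasing on a fixed neighborhood of $s=0$, then $|e_{m,\alpha}|\le n^{-B}\eps$.
\end{lemma}

\begin{proof}
1. Put $\kappa=n^{-B-10}$, so that $\delta^{R+1}\le\kappa$. Let $W=(W^+,W^-)$ be a real pair that is $O(\kappa)$-close to $\tilde y$ in $C^4$, on $\T$ or on a strip. Its involutions are obtained by solving
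\[
\frac{W^\pm(\theta)-W^\pm(\theta')}{\sin\frac12(\theta-\theta')}=0
\]
for $\theta'$ near $g_{\pm1}(\theta)$. At $W=\tilde y$ the $\theta'$-derivative of the left side is $\partial_\theta\tilde y^\pm/\sin(\theta\mp\alpha)$, which is bounded away from zero. So the implicit function theorem applies uniformly, and the involutions are $O(\kappa)$-close to $g_{\pm1}$ in $C^3$. Let $F_W$ be their product and put
\[
G(W)=m^{-1}\big(F_W^m-\id-4m\alpha\big),\qquad\text{so that }G(\tilde y)=0 .
\]
The first $m$ iterates of $F_W$ are $O(m\kappa)$-close to rotations in $C^2$, and $m\kappa\le\delta$. So forming them costs only the fraction $O(\delta)$ of the width. On the reduced strip, the chain rule bounds $G$ and its derivative $DG$ by $C$, and $D^2G$ by $Cm^3$. In these bounds variations are measured in $C^4$ and values in $C^0$.

\smallskip\noindent
2. At $W=\tilde y$, the variation $z$ changes the involutions by $-2E^\pm$. It therefore changes $F_W$ by $-2E\circ g_{-1}$. The function $DG(\tilde y)z$ is the average of $m$ translates of this by multiples of $4\alpha$. Since $4m\alpha\in2\pi\Z$, its $m$-th Fourier coefficient is $-2\hat E(\alpha,m)$, by \eqref{eq:even}.

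\smallskip\noindent
3. Let $|\alpha'-\alpha_0|\le2\delta$. By \eqref{eq:nf}, the chess billiard of $Y$ at parameter $s(\alpha')$, conjugated by $\phi_{\alpha'}$, is $O(\kappa)$-close to the rotation by $4\alpha'$. So its rotation number satisfies $2\pi\rr=4\alpha'+O(\kappa)$. By continuity there is $s_*=s(\alpha)+O(\kappa)$ at which $2\pi\rr=4\alpha$.

Define $y_*$ and $z_*$ like $y$ and $z$, with $s_*$ in place of $s(\alpha)$. For $V=Z$, Lemma \ref{lem:close} and Taylor's formula on $\T$ give
\[
0=G\big(\Phi_{s_*}(Y)\circ\phi_\alpha\big)=G(y_*)+DG(y_*)z_*+O(m^3\eps^2).
\]
Now $y_*$ is holomorphic and $O(\kappa)$-close to $\tilde y$ on $S_{(1-C\delta)\sigma}$. So $G(y_*)$ is bounded on a strip of the same form. Also $DG(y_*)z_*-DG(\tilde y)z$ is linear in $V$ and bounded by $Cm^3\kappa\|V\|_{4,\eta}$ on $S_{(1-C\delta)\eta}$. Taking $m$-th Fourier coefficients proves the first assertion, with $e_{m,\alpha}=\frac12\widehat{G(y_*)}(m)$.

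\smallskip\noindent
4. Under the last hypothesis, $G_s:=G(\Phi_s(X)\circ\phi_\alpha)$ vanishes at some $s_{**}=s(\alpha)+O(\kappa)$. We have $\partial_sG_s\ge c$ because $\tau_\pm>0$, and $G_{s_*}=O(\eps)$. Hence $|s_*-s_{**}|\le C\eps$. Up to $O(m^3\kappa)$, the function $\partial_sG_s$ is $DG(\tilde y)$ applied to a pair with as many bounded derivatives as we wish. So its $m$-th Fourier coefficient is $O(n^{-B-1})$. Integrate from $s_{**}$ to $s_*$.
\end{proof}

\subsection{Summation over resonances}
Let $\chi(\alpha,p)\ge0$ be supported in $|\alpha-\alpha_0|\le\delta$, at least $C^2$ in $\alpha$, with $\int\chi\,d\alpha=1$ for every $p$. With $p=\phi_\alpha(\theta)$, put
\[
\psi(\alpha,\theta)=\chi(\alpha,p)\,e^{-inp}\,\frac{\partial_\theta\tilde y^+\,\partial_\theta\tilde y^-}{\det D\Phi_{s(\alpha)}(X(p))}=\sum_{m\in\Z}\psi_m(\alpha)e^{-im\theta}.
\]
Let $\psi^\flat$ be the part of the sum with $n/2\le m\le2n$. We use the pairing $\jb{F,\psi}=\frac1{2\pi}\iint F\psi\,d\theta\,d\alpha$, for which
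\begin{equation}\label{eq:pair}
\jb{E^\pm,\psi\circ g_l}=\sum_m\int\psi_m(\alpha)\hat E^\pm\big(\alpha,(-1)^lm\big)e^{-2ilm\alpha}\,d\alpha .
\end{equation}

For $L\ge1$ let $I_\pm=\{-2L,\dots,2L\}\cup\{\pm(2L+1)\}$. The set $\{g_l:l\in I_\pm\}$ is invariant under right composition with $g_{\pm1}$. We need $\jb{\xi^\pm,\psi\circ g_l}$ for $l\in I_\pm$, and we give it a meaning in two situations.
\begin{enumerate}
\item[(i)] $\psi\circ g_l$ vanishes near the poles of $\xi^\pm$ for all $l\in I_\pm$. We integrate over real $\theta$.
\item[(ii)] $\sigma>0$, $\chi$ is independent of $p$, and $V$ is a trigonometric polynomial. We integrate in $\theta$ over a closed contour in the half-strip $(-1)^l\Im\theta<0$, oriented from left to right.
\end{enumerate}

\begin{lemma}\label{lem:sum}
Let $h_V=V_+X_-'-V_-X_+'$. In both situations
\[
\hat h_V(n)=\mathcal SV-\mathcal R_0-\sum_{j=1}^3(\mathcal R_j^+-\mathcal R_j^-),
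\]
where
\begin{gather*}
\mathcal SV=\sum_{n/2\le m\le2n}\frac\pi m\sum_{\alpha\in\frac\pi{2m}\Z}\psi_m(\alpha)\hat E(\alpha,m),\\
\mathcal R_0=\jb{\xi^+-\xi^-,\psi}-\hat h_V(n),\qquad
\mathcal R_1^\pm=\sum_{l\in I_\pm\setminus\{0\}}\jb{\xi^\pm,\psi\circ g_l},\\
\mathcal R_2^\pm=\sum_{l\in I_\pm}\jb{E^\pm,(\psi^\flat-\psi)\circ g_l},\qquad
\mathcal R_3^\pm=\sum_{l\notin I_\pm}\jb{E^\pm,\psi^\flat\circ g_l}.
\end{gather*}
Moreover, $\mathcal R_0$ is the integral of $\chi e^{-inp}$ against an expression linear in $V(p)$ whose coefficients are $O(\delta^{R+1})$.
\end{lemma}

\begin{proof}
Apply Poisson summation to \eqref{eq:pair}, separately for even and odd $l$, and use \eqref{eq:even}. This gives $\sum_{l\in\Z}\jb{E,\psi^\flat\circ g_l}=\mathcal SV$.

Next, the substitution $\theta\mapsto g_{\pm1}(\theta)$ and the invariance of $I_\pm$ give
\[
\sum_{l\in I_\pm}\jb{E^\pm,\psi\circ g_l}=\sum_{l\in I_\pm}\jb{\xi^\pm,\psi\circ g_l}.
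\]
In situation (ii) we first move the contour on the left side, where there are no poles. The substitution exchanges the two half-strips and also changes the parity of $l$. The identity follows.

Finally,
\[
z^+\partial_\theta y^--z^-\partial_\theta y^+=\det D\Phi_{s(\alpha)}(X(p))\,h_V(p)\,\partial_\theta\phi_\alpha .
\]
So replacing $\tilde y$ by $y$ in $\jb{\xi^+-\xi^-,\psi}$ gives exactly $\hat h_V(n)$. The difference is controlled by \eqref{eq:nf}.
\end{proof}

\subsection{An estimate on the real axis}

\begin{proposition}\label{prop:real}
Let $k\ge4$ and $B_k=2k+20$. If $\eps\le n^{-B_k}$, then
\[
|\hat h(n)|\le Cne^{-\sigma n/4}+Cn^{2-k-k/20}\|Z\|_{k+1}.
\]
Under the last hypothesis of Lemma \ref{lem:lin} the first term can be omitted.
\end{proposition}

\begin{proof}
Take $\delta=n^{-1/10}$, $L=\lfloor n^{1/20}\rfloor$, $V=Z$, and $B=2k+10$ in Lemma \ref{lem:lin}.

\smallskip\noindent
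1. We choose $\chi$ so as to be in situation (i). Let $\beta\in C_c^\infty((-1,1);[0,1])$ equal $1$ on $[-\frac12,\frac12]$, and put
\[
\chi_0(\alpha,p)=\beta\Big(\frac{\alpha-\alpha_0}\delta\Big)\prod_{j\text{ odd},\ |j|\le4L+3}\Big(1-\beta\big(\delta^{-2}\sin(\phi_\alpha^{-1}(p)-j\alpha)\big)\Big).
\]
Fix $p$ and $j$. For $|\alpha-\alpha_0|\le\delta$, the function $\phi_\alpha^{-1}(p)-j\alpha$ has $\alpha$-derivative $-j-\phi_1(p)+O(\delta)$, so it varies by $O(L\delta)=o(1)$. If it comes within $O(\delta^2)$ of $\pi\Z$, then $g_j^0(p)=p+o(1)$ in $\T$. In that case its derivative is $-\frac12w_j(p)+o(1)$, which is bounded away from zero by \eqref{eq:twist}. So each factor of the product differs from $1$ on a set of $\alpha$ of length $O(\delta^2)$.

Since $L\delta^2=o(\delta)$, we get $\int\chi_0\,d\alpha\ge\delta/2$. Put $\chi=\chi_0/\int\chi_0\,d\alpha$. Then $\chi=O(\delta^{-1})$, and each derivative costs at most a factor $n^{1/3}$. On the support of $\psi\circ g_l$ with $l\in I_\pm$ we have $|\sin(\theta\mp\alpha)|\ge\delta^2/2$.

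\smallskip\noindent
2. For each $m$ there are $O(m\delta)$ resonances in the support of $\psi_m$, and $\psi_m=O(\delta^{-1})$. Lemma \ref{lem:lin} therefore gives $|\mathcal SZ|\le Cne^{-\sigma n/4}+Cn^{-2k}\eps$. Under its last hypothesis the first term is absent. Also $\mathcal R_0=O(n^{-2k}\eps)$.

The $j$-th $\theta$-derivative of $e^{in\theta}\psi$ is $O(\delta^{-1}(n\delta)^j)$. Taking $j$ large shows that $\psi-\psi^\flat=O(n^{-2k-1})$. Hence $\mathcal R_2^\pm=O(n^{-2k}\eps)$.

\smallskip\noindent
3. In a term of $\mathcal R_1^\pm$ use $p=\phi_\alpha(\theta)$ as the variable of integration. The term becomes
\[
\iint a_l(\alpha,p)\cdot Z(p)\,e^{-in\Gamma_l(p)}\,d\alpha\,dp,\qquad|\partial_\alpha^ja_l|\le Cn^{1+j/3}.
\]
We have $\partial_\alpha\Gamma_l=w_l+O(|l|\delta)$, so $|\partial_\alpha\Gamma_l|\ge c|l|$ by \eqref{eq:twist}. Also $|\partial^j_\alpha\Gamma_l|\le C|l|^j$. Each integration by parts in $\alpha$ gains $n^{-2/3}$ and does not differentiate $Z$. Hence $\mathcal R_1^\pm=O(n^{-2k}\eps)$.

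\smallskip\noindent
4. For $j\le k$ and $n/2\le m\le2n$ we have
\[
|\partial_\alpha^j\psi_m|\le C\delta^{-1}n^j,\qquad|\partial_\alpha^j\hat E^\pm(\alpha,m)|+|\partial_\alpha^j\hat E^\pm(\alpha,-m)|\le Cn^{j-k}\|Z\|_{k+1}.
\]
After $k$ integrations by parts, each integral in \eqref{eq:pair} is at most $C(|l|n)^{-k}\|Z\|_{k+1}$. Summing over $m$ and over $|l|>2L$ gives $|\mathcal R_3^\pm|\le Cn^{1-k}L^{1-k}\|Z\|_{k+1}$. Lemma \ref{lem:sum} completes the proof.
\end{proof}

\subsection{An estimate on a strip}
The next estimate retains almost the full width $\sigma$. The price is a polynomial loss on the higher frequencies of $Z$.

\begin{proposition}\label{prop:strip}
For each $B\ge1$ there is $B'\ge2$, depending only on $B$ and $Y$, with the following property. Suppose that $\eps\le n^{-B'}$ and $\sigma\ge2B'n^{-1}\log n$. Put $\sigma_n=\sigma-B'n^{-1}\log n$ and $n_1=(1+1/B')n$. Then
\[
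|\hat h(n)|\le n^{B'}(e^{-\sigma n}+\eps^2)+n^{-B}\sum_{|j|\le n_1}e^{-\sigma_n(n-|j|)_+}|\hat Z(j)|+\sum_{|j|>n_1}|j|^{B'}|\hat Z(j)| .
\]
\end{proposition}

\begin{proof}
1. We shall choose constants $K$, $\mu$, $L$, $C_1$, in this order, depending only on $B$ and $Y$. Put
\[
r=\lceil\log n\rceil,\qquad\delta=Kr/n,\qquad\chi(\alpha)=c_r\,\delta^{-1}\Big(1-\frac{(\alpha-\alpha_0)^2}{\delta^2}\Big)_+^r,
\]
where $c_r=O(\sqrt r)$ makes the integral equal to $1$. On its support $\chi$ is a polynomial. So we may deform the segment $[\alpha_0-\delta,\alpha_0+\delta]$ to either semicircle with the same endpoints. On these semicircles $|\chi|=c_r\delta^{-1}(2|\Im\alpha|/\delta)^r$. Since $\sup_{x>0}(2x)^re^{-aKrx}=(2/(eaK))^r$, we get
\begin{equation}\label{eq:semi}
\int_{\rm semicircle}|\chi(\alpha)|\,e^{-an|\Im\alpha|}\,|d\alpha|\le C(aK)^{-r},\qquad a>0 .
\end{equation}

Let $\mathcal S'V$ be the sum $\mathcal SV$ with $\mathcal L_{m,\alpha}V$ in place of $\hat E(\alpha,m)$. Define the linear functional
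\[
\mathcal KV=\hat h_V(n)-\mathcal SV+\mathcal S'V .
\]
Directly from the definition, $|\mathcal KV|\le n^3\|V\|_4$. We claim that for trigonometric polynomials $V$,
\begin{equation}\label{eq:K}
|\mathcal KV|\le n^{-B-6}\|V\|_*,\qquad\text{where }\|V\|_*=e^{-\eta n}\|V\|_{4,\eta}\text{ and }C_1\delta\le\eta\le\sigma-C_1\delta .
\end{equation}
By Lemma \ref{lem:sum} in situation (ii), it suffices to bound $\mathcal S'V$ and the remainders.

\smallskip\noindent
2. Consider a term of $\mathcal R_1^\pm$. Use $p=\phi_\alpha(\theta)$ as the variable of integration, on the line $\Im p=-(-1)^l\eta$. At fixed $p$, the integrand is holomorphic in $|\alpha-\alpha_0|\le\delta$. Indeed, if $C_1$ is large compared with $L$ and $C_Y$, then all arguments remain in $S_\sigma$, and $\theta$ remains at distance at least $\delta$ from the poles. In particular $|\partial_\theta\tilde y^\pm|^{-1}\le Cn$.

Deform $\alpha$ to the semicircle on which $l\,\Im\alpha\le0$. We have
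\[
\Gamma_l(p)=g_l^0(p)+w_l(p)(\alpha-\alpha_0)+O(\delta^2),\qquad w_l(p)=w_l(\Re p)+O(\sigma).
\]
So \eqref{eq:twist} gives
\[
|e^{-in\Gamma_l(p)}|\le e^{-\eta n}\,e^{-c_Yn|\Im\alpha|}\,e^{Cn\delta(\sigma+\delta)}.
\]
The last factor is at most $n$ when $\sigma$ is small. By \eqref{eq:semi}, $|\mathcal R_1^\pm|\le Cn^2(c_YK)^{-r}\|V\|_*$. We fix $K\ge1$ with $\log(c_YK)\ge B+10$.

\smallskip\noindent
3. For complex $|\alpha-\alpha_0|\le\delta$, the maps $\phi_\alpha$ and $g_{\pm1}$ change $|\Im\theta|$ by at most $C_Y\delta$. Write $\psi_m=\chi\tilde\psi_m$. For a suitable $d=C_Y\delta$, \eqref{eq:fourier} gives
\begin{equation}\label{eq:psi}
|\tilde\psi_m(\alpha)|\le Ce^{nd}e^{-(\sigma-d)|m-n|},\qquad|\hat E^\pm(\alpha,m)|\le Ce^{-(\eta-d)|m|}\|V\|_{4,\eta}.
\end{equation}
Choose $\mu$, depending on $K$ and $Y$, with $e^{2nd}\le n^{\mu-1}$. Since $|m|\ge n-|m-n|$, we obtain
\begin{equation}\label{eq:prod}
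|\tilde\psi_m(\alpha)|\,\big(|\hat E^\pm(\alpha,m)|+|\hat E^\pm(\alpha,-m)|\big)\le n^\mu e^{-(\sigma-\eta)|m-n|}\|V\|_* .
\end{equation}

For $\mathcal R_3^\pm$ use \eqref{eq:pair}, and again deform to the semicircle on which $l\,\Im\alpha\le0$. There $|e^{-2ilm\alpha}|\le e^{-|l|n|\Im\alpha|}$, because $m\ge n/2$. By \eqref{eq:semi} and \eqref{eq:prod},
\[
|\mathcal R_3^\pm|\le Cn^{\mu+1}\sum_{|l|>2L}|l|^{-r}\,\|V\|_* .
\]
We fix $L$ with $\log L\ge\mu+B+10$.

In $\mathcal R_2^\pm$ we keep $\alpha$ real. Only $|m-n|>n/2$ occurs, so \eqref{eq:prod} gives $|\mathcal R_2^\pm|\le Cn^{\mu+1}e^{-C_1Kr/2}\|V\|_*$. We fix $C_1\ge2(\mu+B+10)$, large enough also for Step 2.

Now apply Lemma \ref{lem:lin} with exponent $\mu+B+10$, which fixes $R$. Since $C\sigma\le1$, the functional $\mathcal L_{m,\alpha}$ obeys the second bound in \eqref{eq:psi} with the extra factor $n^{-\mu-B-10}$. Hence $|\mathcal S'V|\le n^{-B-8}\|V\|_*$. Moving the contour to $\Im p=-\eta$ gives $|\mathcal R_0|\le C\delta^{R+1}\|V\|_*$. This proves \eqref{eq:K}.

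\smallskip\noindent
4. Take $B'$ large, and in particular with $C_1\delta\le B'n^{-1}\log n$. By Lemma \ref{lem:lin} and the first bound in \eqref{eq:psi},
\[
|\hat h(n)-\mathcal KZ|=|\mathcal SZ-\mathcal S'Z|\le n^{B'}(e^{-\sigma n}+\eps^2).
\]
Expand $Z$ in its Fourier series. To the modes $|j|\le n$ apply \eqref{eq:K} with $\eta=\sigma_n$. To the modes $n<|j|\le n_1$ apply it with $\eta=C_1\delta$, noting that $e^{\eta(|j|-n)}\le n$. To the remaining modes apply $|\mathcal KV|\le n^3\|V\|_4$.
\end{proof}

\section{Analyticity of the boundary}

In this section we prove Theorem \ref{thm:main}. For an integer $a$ put $C_a=1+e\sup_n\jb n^a|\hat Y(n)|$, and consider the statement
\[
H_a(N,\omega):\qquad|\hat Y(n)|\le C_a\jb n^{-a}\exp\big(-\omega\min(1,|n|/N)\big)\quad\text{for all }n .
\]
It holds whenever
\begin{equation}\label{eq:start}
\omega\le\sqrt N\qquad\text{and}\qquad\jb n^a|\hat Y(n)|\le e^{-\omega}\ \text{ for }|n|\ge\sqrt N .
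\end{equation}
We always use the approximant $X=\Pi_NY$, which has the required symmetries. Then $\hat Z(n)=\hat Y(n)$ for $|n|>N$, and $\hat Z(n)=0$ otherwise. Since $h$ is real, the estimates of \S\ref{sec:res} also apply to $\hat h(-n)$.

\subsection{Beyond polynomial decay}

\begin{proposition}\label{prop:log}
For every $B$ we have $|\hat Y(n)|\le e^{-B\log^2|n|}$ when $|n|$ is large enough.
\end{proposition}

\begin{proof}
Let $B\ge1$ be an integer. Put $k=20(B+\nu+7)$, $a=k+3$ and $B_0=4k+\nu+B+5$. We claim that if $N$ is large, $\omega/N$ is small and $\omega\ge B_0\log N$, then
\begin{equation}\label{eq:step1}
H_a(N,\omega)\ \Longrightarrow\ H_a(40N,\ \omega+B\log N).
\end{equation}

Put $\sigma=\omega/(2N)$. For $|n|\le N$ we have $e^{\sigma|n|}|\hat Y(n)|\le(C_a|\hat Y(n)|)^{1/2}$. Since $Y$ is smooth, $X$ is an $(A,D)$-approximant of width $\sigma$ for every $A$, with $D$ independent of $N$ and $\omega$. Also $\eps\le\|Z\|_{k+1}\le e^{-\omega}$.

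We next show that
\begin{equation}\label{eq:hhigh}
|\hat h(n)|\le Ce^{-\omega}|n|^{2-k-k/20}\qquad\text{for }|n|\ge16N .
\end{equation}
For $|n|\le e^{\omega/B_k}$ this follows from Proposition \ref{prop:real}, because
\[
e^{-\sigma|n|/4}\le e^{-\omega}e^{-\omega|n|/(16N)}\le e^{-\omega}|n|^{-B_0/2}.
\]
For larger $|n|$, use that $h$ is bounded in every $C^j$, uniformly in $N$. This gives $|\hat h(n)|\le C|n|^{-B_k-2k}\le Ce^{-\omega}|n|^{-2k}$.

Split $h=h'+h''$ with $h'=\Pi_{16N}h$. By \eqref{eq:fourier}, \eqref{eq:hhigh} and $\|h\|_0\le Ce^{-\omega}$,
\[
\|h''\|_{a+\nu}\le Ce^{-\omega}N^{-B-1},\qquad\|h'\|_{a+\nu,\sigma}\le CN^{a+\nu+1}e^{7\omega}.
\]
Apply Lemma \ref{lem:T} to each piece. For $|n|\ge20N$ we have $\sigma|n|\ge10\omega$, and so
\[
|\hat Y(n)|\le C\jb n^{-a}\big(e^{-\omega}N^{-B-1}+N^{a+\nu+1}e^{-3\omega}\big)\le\jb n^{-a}e^{-\omega}N^{-B}.
\]
For $|n|<20N$ the new bound follows from the old one, since $B\log N\le\omega$. This proves \eqref{eq:step1}.

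By smoothness and \eqref{eq:start}, $H_a(N_0,B_0\log N_0)$ holds for large $N_0$. The side conditions persist under \eqref{eq:step1}. So $H_a(N_j,\omega_j)$ holds with $N_j=40^jN_0$ and $\omega_j\ge\frac12Bj(j-1)\log40$. Since $2\log40<8$, we get $|\hat Y(n)|\le e^{-\frac B8\log^2|n|}$ for large $|n|$. As $B$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Exponential decay}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $B=\nu+3$. Let $B'$ and $A$ be as required by Proposition \ref{prop:strip} and Lemma \ref{lem:T}, and put $a=A+2$. We claim that there is $C_2$ with the following property. If $N$ is large, $\sigma=\omega/N$ is small and $\omega\ge\log^2N$, then
\begin{equation}\label{eq:step2}
H_a(N,\omega)\ \Longrightarrow\ H_a\big(\tfrac54N,\ \tfrac54N\sigma'\big),\qquad\sigma'=(1-C_2\omega^{-1/2})\sigma .
\end{equation}
Under $H_a(N,\omega)$, the pair $X$ is an $(A,CC_a)$-approximant of width $\sigma$, and $\eps\le e^{-\omega}$.

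\smallskip\noindent
1. Put $\bar\sigma=\sigma-2B'N^{-1}\log N$ and $B_1=2B'(B+B'+1)$. Define a weight $W$ and a number $M$ by
\[
\log W(n)=\min\big(\bar\sigma|n|,\ \tfrac32\omega+B_1\log^2\jb n\big),\qquad B_1\log^2\jb M=\omega/4 .
\]
The second expression can be the smaller one only for $|n|\ge N$, where its slope is less than $\bar\sigma$. So $W$ increases with $|n|$, and
\begin{equation}\label{eq:W1}
W(n)\le e^{\bar\sigma(|n|-|j|)_+}W(j)\qquad\text{for all }n,j .
\end{equation}
Checking the two expressions separately gives
\begin{equation}\label{eq:W2}
W(j)\ge|j|^{B+B'+1}W(n)\qquad\text{for }|n|\ge N/2,\quad|j|>(1+1/B')|n| .
\end{equation}
By Proposition \ref{prop:log}, $Q=\sup_nW(n)|\hat Z(n)|$ is finite. Lemma \ref{lem:T}, applied to $e^{ijp}$ with $\eta=0$ and $\eta=\sigma$, gives
\[
|\hat Z(n)|\le C\sum_j\jb j^\nu e^{-\sigma(|n|-|j|)_+}|\hat h(j)| .
\]
Together with \eqref{eq:W1} this yields
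\begin{equation}\label{eq:Q}
Q\le C\sum_n\jb n^\nu W(n)|\hat h(n)| .
\end{equation}

\smallskip\noindent
2. We estimate the sum in three ranges.

For $|n|<N/2$ we have $W(n)\le e^{\omega/2}$ and $|\hat h(n)|\le Ce^{-\omega}$. These terms contribute $O(1)$.

For $|n|>M$ we have $\log W(n)\le7B_1\log^2\jb n$. The Fourier coefficients of $Z$ and $X'$ are bounded by $\jb n|\hat Y(n)|$. So Proposition \ref{prop:log} gives $|\hat h(n)|\le Ce^{-8B_1\log^2\jb n}$, uniformly in $N$. These terms also contribute $O(1)$.

For $N/2\le|n|\le M$ we have $\log|n|\le\sqrt\omega$, so Proposition \ref{prop:strip} applies, with $\sigma_{|n|}\ge\bar\sigma$. In this range $W(n)\le\min(e^{\sigma|n|},e^{7\omega/4})$. Using \eqref{eq:W1} and \eqref{eq:W2} for the two sums in that proposition, we obtain
\[
W(n)|\hat h(n)|\le2|n|^{B'}+C|n|^{1-B}Q .
\]

Since $B=\nu+3$, \eqref{eq:Q} now reads $Q\le C\jb M^{B'+\nu+1}+CN^{-1}Q$. For large $N$ it follows that $Q\le e^{C\sqrt\omega}$.

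\smallskip\noindent
3. We have shown that $|\hat Y(n)|\le e^{C\sqrt\omega}/W(n)$ for $|n|>N$. To obtain \eqref{eq:step2} for these $n$ we need
\[
C\sqrt\omega+a\log\jb n+\sigma'\min(|n|,\tfrac54N)\le\log W(n).
\]
The left side is at most $\frac32\omega+B_1\log^2\jb n$ when $N$ is large. Since $\log N\le\sqrt\omega$, we have $\bar\sigma-\sigma'\ge(C_2-2B')\sqrt\omega/N$. So the left side is also at most $\bar\sigma|n|$ once $C_2$ is large. For $|n|\le N$ the new bound follows from the old one. This proves \eqref{eq:step2}.

\smallskip\noindent
4. By Proposition \ref{prop:log} and \eqref{eq:start}, $H_a(N_0,\log^2N_0)$ holds for large $N_0$. Iterate \eqref{eq:step2}. At each step $\sigma$ decreases and $\omega$ grows by a factor at least $9/8$, so the side conditions persist. The series $\sum_j\omega_j^{-1/2}$ converges, and therefore the widths tend to a limit $\sigma_\infty>0$. Thus $|\hat Y(n)|\le C_ae^{-\sigma_\infty|n|}$ for all $n$. So $Y$ is a real-analytic embedding, and $\partial\Omega$ is real analytic.
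\end{proof}

\section{Consequences and examples}\label{sec:ex}

In this section $\mathcal N\equiv1$.

\subsection{Attractors and the spectrum}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
By Theorem \ref{thm:main}, the nondecreasing function $\rr$ is not strictly increasing on any interval in $\Lambda$. So every such interval contains a subinterval on which $\rr$ is constant. Proposition \ref{prop:known}(a) gives part (a). By Proposition \ref{prop:known}(b), the square of every Morse--Smale frequency lies in the closed set $\Spec_{\rm ac}(P)$. This gives part (b).

If $\Omega$ is convex, its Gauss map is monotone of degree one. Each regular value therefore has exactly one preimage, at which the curvature is positive. By Sard's theorem the regular values form an open dense set. The domain is $\lambda$-simple whenever the four unit normals to the two ray directions are regular values. So $\Lambda$ is dense in $(0,1)$, and part (c) follows.
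\end{proof}

\subsection{The exceptional domains}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Every unlocked band contains a frequency $\lambda_0$ whose rotation number is a quadratic irrational. Use the normalization \eqref{eq:Phi}. Each exceptional domain is then described by $\lambda_0$ and by a pair $Y$ in one of countably many sets $\mathcal Y(\alpha_0,j)$. This set consists of the pairs from \S\ref{sec:dyn} whose rotation number is strictly increasing for $|s|<1/j$.

Our constants depend on $Y$ only through $\alpha_0$, $j$, finitely many derivatives, and lower bounds for $\tau_\pm$ and $|Y_\pm'(p)/\sin(p\mp\alpha_0)|$. So they are uniform on a small $C^\infty$ neighborhood $\mathcal U$ of any point in $\mathcal Y(\alpha_0,j)$.

Let $X,Y\in\mathcal U$ be distinct, and regard $X$ as an approximant of $Y$ of width $0$. Take $k=20(\nu+5)$. For all $|n|$ above a fixed threshold,
\[
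|\hat h(n)|\le C|n|^{2-k-k/20}\|Z\|_{k+1}.
\]
For $|n|\le\eps^{-1/B_k}$ this is the last assertion of Proposition \ref{prop:real}. For larger $|n|$ it follows from $|\hat h(n)|\le C|n|^{-B_k-2k}$. By Lemma \ref{lem:T},
\[
\|Z\|_{k+1}\le C\|\Pi_Nh\|_{k+1+\nu}+CN^{-1}\|Z\|_{k+1}.
\]
Fixing $N$ large gives $\|Z\|_{k+1}\le C\|Z\|_0$. Hence $\|Z\|_0\le2\|\Pi_{N'}Z\|_0$ for a fixed large $N'$.

So on $\mathcal U$ the pair $Y$ is a Lipschitz function of $\Pi_{N'}Y$. For $\lambda_0$ in a compact subinterval of $(0,1)$, the boundary is a Lipschitz function of $(\lambda_0,\Pi_{N'}Y)$. Countably many neighborhoods $\mathcal U$ cover $\mathcal Y(\alpha_0,j)$, and the theorem follows.
\end{proof}

\subsection{Examples}
A connected analytic curve that contains an arc of a line or an ellipse is contained in that line or ellipse. Theorem \ref{thm:dense}(c) therefore applies to every convex polygon with smoothly rounded corners. It also applies to every smooth convex domain obtained by modifying an ellipse along a proper arc. However small the modification, the pure point spectrum of \cite[Theorem 2]{CL} gives way to an operator whose absolutely continuous spectrum is all of $[0,1]$.

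The smoothness assumption cannot simply be dropped. An upright rectangle has a strictly increasing rotation number and pure point spectrum \cite{CL}, and its boundary is not analytic.

Finally, finitely many periods do not suffice in Theorem \ref{thm:main}. Let $\Omega$ be a smooth convex domain of positive curvature with the symmetries of an upright regular $2q$-gon. It need not be analytic. When both ray directions are perpendicular to mirrors of $\Omega$, the maps $\gamma^\pm$ are Euclidean reflections. Then $b$ is the same rotation of finite order as for the disk. With $q$ sufficiently divisible, the conclusion of Lemma \ref{lem:close} thus holds at any prescribed finite set of rational rotation numbers.

\end{document}
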